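\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\td}{\operatorname{trdeg}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ab}{\mathrm{ab}}

\begin{document}
\title{Common zeros of exponential polynomials\\ and square-root GCD inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that two coprime exponential polynomials, with arbitrary complex coefficients and frequencies, have at most polylogarithmically many common zeros in a disc. After scaling the frequencies, the constants depend only on the number of terms and the degrees of the coefficients. Shapiro's conjecture predicts finiteness for constant coefficients, and remains open.

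We also determine the optimal exponent in the GCD inequality for a Zariski dense entire curve in a semi-abelian variety, in two cases: curves of finite order in any dimension, and arbitrary curves in dimension two. The bound $\varepsilon T(r,f)$ of Noguchi, Winkelmann and Yamanoi can be replaced by $T(r,f)^{1/2+\varepsilon}$, and $1/2$ cannot be lowered. For curves of finite order, the same exponent governs the cost of truncating a counting function at level one.
\end{abstract}

\tableofcontents

\section{Introduction}

This article gives upper bounds for the number of times an entire curve in a semi-abelian variety meets a subvariety of codimension at least two. We state the results first. Their history is discussed in \S\ref{classical}, and the notation of Nevanlinna theory is recalled in \S\ref{notation}.

Let $\mathcal E$ be the ring of exponential polynomials $\sum_j P_j(z)e^{\lambda_jz}$, where $P_j\in\CC[z]$ and $\lambda_j\in\CC$. Two nonzero elements are \emph{coprime} if all their common divisors in $\mathcal E$ are units.

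\begin{theorem}[Common zeros]\label{shapiro}
For every integer $s\geq1$ there are constants $C,c>0$ with the following property. Let
\[
F=\sum_{j=1}^sP_j(z)e^{\lambda_jz},\qquad G=\sum_{j=1}^sQ_j(z)e^{\lambda_jz}
\]
be coprime, with $\deg P_j,\deg Q_j\leq s$ and $|\lambda_j|\leq L$. Then every disc of radius $r$ contains at most
\[
C\bigl(\log(2+Lr)\bigr)^c
\]
distinct common zeros of $F$ and $G$.
\end{theorem}

No algebraicity or Diophantine condition is imposed on the coefficients or the frequencies, and the centre of the disc is arbitrary.

For nonlinear exponents such a bound is false: $\sin\pi z$ and $\sin\pi z^2$ both vanish on $\ZZ$. The next theorem shows that this example has essentially the largest possible size.

\begin{theorem}[Square-root GCD inequality]\label{gcd}
Let $A$ be a complex semi-abelian variety and let $f\colon\CC\to A$ be a holomorphic map with Zariski dense image. Let $\varepsilon>0$.
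\begin{enumerate}
\item If $f$ has finite order and $Y\subseteq\CC\times A$ is a closed subscheme of codimension at least $2$, then
\[
N(r,f,Y)\leq T(r,f)^{1/2+\varepsilon}
\]
for all large $r$.
\item If $\dim A\geq2$ and $Y\subseteq A$ is a finite subscheme, the same inequality holds for $f$ of arbitrary growth, for all $r$ outside a set of finite measure.
\end{enumerate}
In neither statement can $1/2$ be replaced by a smaller number.
\end{theorem}

Part (2) covers every subscheme of codimension two in a semi-abelian surface. In particular it bounds the common zeros of $f_1-1$ and $f_2-1$ for zero-free entire functions $f_1,f_2$ that are multiplicatively independent modulo constants.

\begin{corollary}[Truncation]\label{abc}
Let $f\colon\CC\to A$ be Zariski dense and of finite order, and let $D$ be a reduced divisor on $A$. For every $\varepsilon>0$ and all large $r$,
\[
N(r,f,D)-N^{(1)}(r,f,D)\leq T(r,f)^{1/2+\varepsilon}.
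\]
The exponent $1/2$ is optimal.
\end{corollary}

\subsection{Classical problems on common zeros}\label{classical}

The following conjecture goes back to Shapiro \cite{Sh}.

\begin{conjecture}\label{conj}
Two exponential polynomials with constant coefficients that have infinitely many common zeros have a common divisor which is not a unit.
\end{conjecture}

Van der Poorten and Tijdeman \cite{PT} deduced it from the Skolem--Mahler--Lech theorem when the frequencies of one of the two functions are commensurable. D'Aquino, Macintyre and Terzo \cite{DMT} proved that it follows from Schanuel's conjecture. For arbitrary complex coefficients and frequencies, the best unconditional bound known to us for the number of common zeros in $|z|\leq r$ is $o(r)$. It follows from the inequality (\ref{old}) below.

Theorem \ref{shapiro} replaces $o(r)$ by a power of $\log r$. It does not prove Conjecture \ref{conj}, because our method cannot exclude a very sparse infinite sequence of common zeros.

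\subsection{Counting functions and reformulation of the problem}\label{notation}

Let $f\colon\CC\to A$ be holomorphic. For a closed subscheme $Y\subseteq\CC\times A$ not containing the graph of $f$, let $\ord_z f^*Y$ be the least vanishing order at $z$ of a local equation of $Y$ along the graph. Put
\[
N(r,f,Y)=\int_1^r\sum_{|z|<t}\ord_zf^*Y\,\frac{dt}{t}.
\]
A subscheme of $A$ is identified with its product with $\CC$. The function $N^{(1)}$ is defined in the same way, with each point counted once. We write $T(r,f)$ for the characteristic function with respect to an ample line bundle on a projective compactification of $A$. For Zariski dense $f$, its order of magnitude is independent of these choices.

For Zariski dense $f$ and $Y\subseteq A$ of codimension at least two, one has
\begin{equation}\label{old}
N(r,f,Y)\leq\varepsilon T(r,f)
\end{equation}
outside a set of finite measure. This is due to Yamanoi \cite{Ya} for abelian varieties and to Noguchi, Winkelmann and Yamanoi \cite{NWY2} in general. Those papers also prove the second main theorem with truncation level one, with the same error term. The case of tori was developed further by Pasten and Wang \cite{PaW} and by Levin and Wang \cite{LW}.

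The arithmetic counterpart of (\ref{old}) begins with Bugeaud, Corvaja and Zannier \cite{BCZ}. Over function fields, Corvaja and Zannier \cite{CZ} obtained a power saving in $\Gm^2$, with exponent $2/3$.

Theorem \ref{gcd} leaves one case of (\ref{old}) unimproved: $f$ of infinite order and $Y$ of positive dimension.

\subsection{Ideas of the proof}

Write $A=V/\Lambda$ with $V=\Lie A$, and $f=\exp\circ h$. The curve $f$ has finite order exactly when $h\colon\CC\to V$ is polynomial \cite{NWY1}.

\medskip\noindent\textbf{Step 1: Counting values.} Suppose that $h$ is polynomial. Each intersection with $Y$ gives an equation $h(z)=y+\kappa$, with $y$ in a fundamental domain and $\kappa\in\Lambda$. The lattice points $\kappa$ lie on a definable set. We combine point counting with functional transcendence, following the strategy of Pila and Zannier \cite{PZ}.

Our definable set can be entirely covered by algebraic curves, as happens for real trigonometric polynomials. A bound for its transcendental part would then say nothing. We therefore count blocks, and prove that, away from the cosets contained in $Y$, the point $y$ is constant on each block that contains a lattice point. Thus $f$ takes few values at its intersections with $Y$. The cosets are handled by passing to quotients of $A$.

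\medskip\noindent\textbf{Step 2: Counting the preimages of a value.} A linear curve in a torus is injective unless its Zariski closure has dimension at most one. This gives Theorem \ref{shapiro}. In general the preimages of a value correspond to lattice points on an algebraic curve, and this is the source of the exponent $1/2$.

\medskip\noindent\textbf{Step 3: Curves of infinite order.} For finite $Y$, Step 1 is unnecessary. If $h(\CC)$ lies on an algebraic curve, Step 2 applies. Otherwise we use interpolation determinants, as in Bombieri and Pila \cite{BP}, together with a zero estimate from Jensen's formula.

\medskip
Section \ref{prelim} contains the facts about semi-abelian varieties, including Step 2. Steps 1 and 3 are carried out in \S\ref{poly} and \S\ref{trans}. The main theorems are deduced in \S\ref{final}.

\section{Semi-abelian varieties and their lattices}\label{prelim}

Let $0\to\Gm^t\to A\to A_\ab\to0$ be a semi-abelian variety, with exponential map $\exp\colon V\to A$ and period lattice $\Lambda$. Write $v\mapsto v_\ab$ for the projection $V\to\Lie A_\ab$, and fix norms on these spaces.

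The variety $A$ is a fibre product of $t$ flat unitary line bundles over $A_\ab$, with their zero sections removed. The logarithms of the flat norms pull back to functions $\re\ell_1,\dots,\re\ell_t$ on $V$, where the $\ell_j$ are complex linear. The real span of $\Lambda$ is
\[
\Lambda_\RR=\{v:\re\ell_1(v)=\dots=\re\ell_t(v)=0\}.
\]
The $\ell_j$ restrict to coordinates on $\Lie\Gm^t$. Hence
\begin{equation}\label{norm}
|v|\asymp|v_\ab|+\sum_j|\ell_j(v)|.
\end{equation}

\subsection{Growth of the lift}

\begin{lemma}\label{growth}
Let $f=\exp\circ h$ be Zariski dense. For $1\leq r<r'$,
\[
\max_{|z|\leq r}|h(z)|+\max_{|z|\leq r}|h_\ab(z)|^2\ll\frac{r'}{r'-r}\bigl(T(r',f)+1\bigr).
\]
\end{lemma}

\begin{proof}
Compactify $A$ by the associated $(\mathbb P^1)^t$-bundle. Jensen's formula for an invariant K\"ahler form on $A_\ab$ bounds the mean of $|h_\ab|^2$ on $|z|=r'$ by $O(T(r',f)+1)$. The first main theorem for the zero and infinity divisors gives the same bound for the mean of $|\re\ell_j(h)|$. Apply the Poisson inequality to $|h_\ab|^2$ and the Schwarz integral formula to $\ell_j(h)$, and use (\ref{norm}).
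\end{proof}

\subsection{Lattice points on algebraic curves}

We use two bounds for the number of integral points in a box of side $H\geq2$ on an irreducible affine variety $W$. Their constants depend only on $\deg W$, the ambient dimension and $\varepsilon$.
\begin{itemize}
\item If $W$ is a curve other than a line, the number is $O(H^{1/2+\varepsilon})$, by Bombieri and Pila \cite{BP,P95}.
\item If $W$ is a surface over $\QQ$ of degree at least $4$ which is not a cylinder over a curve, the number is $O(H^{1+\varepsilon})$. This is a case of the affine dimension growth theorem, in the form proved by Vermeulen \cite{Ve}.
\end{itemize}
The second bound also holds for a surface not defined over $\QQ$. Indeed, its rational points lie in its intersection with a distinct conjugate, which has bounded degree and dimension at most one.

\begin{lemma}\label{lattice}
Assume $\dim A\geq2$. Let $\mathcal C\subseteq V$ be an irreducible algebraic curve with $\exp(\mathcal C)$ Zariski dense in $A$. Let $H,H_\ab\geq2$, and let $\Sigma\subseteq\mathcal C\cap\Lambda$ satisfy
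\[
|\kappa-\kappa'|\leq H,\qquad|\kappa_\ab-\kappa'_\ab|\leq H_\ab\qquad(\kappa,\kappa'\in\Sigma).
\]
Then $\#\Sigma\ll H^\varepsilon(H^{1/2}+H_\ab)$. The constant is uniform under translation of $\mathcal C$.
\end{lemma}

\begin{proof}
Translate so that $0\in\Sigma$. The map $\kappa\mapsto(\kappa,\bar\kappa)$ identifies $\Lambda\otimes\CC$ with the subspace
\[
\{(v,v')\in V\times\overline V:\ \ell_j(v)+\bar\ell_j(v')=0\text{ for all }j\}.
\]
Its intersection with $\mathcal C\times\overline{\mathcal C}$ contains $\Sigma$. This intersection has boundedly many components, of bounded degree and of dimension at most two. Consider one component $W$. Points and curves other than lines contribute $O(H^{1/2+\varepsilon})$.

Suppose that $\mathcal C$ is a line. Its intersection with $\Lambda$ has rank at most one, since otherwise $\exp(\mathcal C)$ would be an elliptic curve. We may assume the rank is one. Then $\mathcal C$ is not contained in $\Lie\Gm^t$, since otherwise $\exp(\mathcal C)$ would be a one-dimensional subtorus. So $\kappa\mapsto\kappa_\ab$ maps $\mathcal C\cap\Lambda$ injectively to a cyclic subgroup of the period lattice of $A_\ab$, and $\#\Sigma\ll H_\ab$.

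Now suppose that $\mathcal C$ is not a line. Then $\mathcal C\times\overline{\mathcal C}$ contains no line, and only the case $W=\mathcal C\times\overline{\mathcal C}$ remains. In this case every $\ell_j$ is constant on $\mathcal C$. By (\ref{norm}), $\Sigma$ lies in a box of side $O(\min(H,H_\ab))$. The surface $W$ has degree $(\deg\mathcal C)^2\geq4$ and is not a cylinder. The second bound above gives $\#\Sigma\ll H^\varepsilon H_\ab$.
\end{proof}

\subsection{Cosets and functional transcendence}

Fix a fundamental domain
\[
\mathcal F=\mathcal P+\RR^t\subseteq V,
\]
where $\mathcal P$ is a half-open parallelepiped for $\Lambda$ in $\Lambda_\RR$, and $\RR^t$ is the Lie algebra of $\RR_{>0}^t\subseteq\Gm^t$. The restriction of $\exp$ to $\mathcal F$ is definable in the o-minimal structure $\RR_{\mathrm{an},\exp}$. Below, ``definable'' refers to this structure, which has analytic cell decomposition \cite{DM}.

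\begin{theorem}[Ax \cite{Ax}; see also \cite{Ki}]\label{ax}
Let $y$ be a nonconstant germ of a holomorphic map from $\CC$ to $V$. Let $B$ be the smallest connected algebraic subgroup of $A$ such that $y$ is constant modulo $\Lie B$. Then
\[
\td_\CC\CC(y,\exp y)\geq\dim B+1.
\]
\end{theorem}

By a \emph{family} we mean a closed algebraic subset $\mathcal Y\subseteq S\times\CC\times A$, where $S$ is a variety. Its \emph{members} are the fibres $Y\subseteq\CC\times A$ over points of $S$. The next lemma is well known. We recall the argument, which appears in \cite{PZ}.

\begin{lemma}\label{cosets}
For every family there is a finite set $\mathcal B$ of nonzero connected algebraic subgroups of $A$ with the following property. If a member $Y$ contains $\{z\}\times(a+B')$ for a subgroup $B'$ of positive dimension, then it contains $\{z\}\times(a+B)$ for some $B\in\mathcal B$.
\end{lemma}

\begin{proof}
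For $(z,a)\in Y$, consider the complex subspaces $U\subseteq V$ with $\{z\}\times(a+\exp U)\subseteq Y$. By analytic continuation this condition can be tested on the unit ball of $U$, so it is definable. A maximal such $U$ is the Lie algebra of an algebraic subgroup, because the Zariski closure of $\exp U$ is a connected algebraic subgroup.

The subspaces which are maximal for some $Y,z,a$ therefore form a set that is both definable and countable. By o-minimality it is finite.
\end{proof}

For $B\in\mathcal B$, put
\[
Y^B=\{(z,a+B)\in\CC\times A/B:\ \{z\}\times(a+B)\subseteq Y\}.
\]
These sets form a family for $A/B$, because the quotient map is Zariski open. Let $Y^\circ$ be the complement in $Y$ of the preimages of all the $Y^B$.

\section{Uniform estimates for curves of finite order}\label{poly}

\subsection{Counting blocks}

A \emph{block} is a connected definable set which coincides with a semialgebraic set near each of its points. Any two points of a block are joined inside it by a continuous semialgebraic path. We use the following two results.

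\begin{theorem}\label{blocks}
Let $H\geq2$.
\begin{enumerate}
\item \emph{(Pila--Wilkie \cite{PW}, in the form of \cite{P11}.)} If $\Theta\subseteq\RR^n$ ranges over a definable family, its integral points of norm at most $H$ lie in $O_\varepsilon(H^\varepsilon)$ blocks contained in $\Theta$.
\item \emph{(Binyamini--Novikov--Zak \cite{BNZ}, block version.)} If $\Theta\subseteq\RR^n$ is restricted sub-Pfaffian, its integral points of norm at most $H$ lie in at most $C(\log H)^c$ blocks contained in $\Theta$. The constants depend only on the format and degree of $\Theta$.
\end{enumerate}
\end{theorem}

Format and degree are understood in the sense of \cite{BNZ,BV}. A restricted sub-Pfaffian set has a cylindrical cell decomposition in which the number, formats and degrees of the cells are bounded in terms of those of the set \cite{BV}.

We apply this to sets defined using the real exponential on a bounded interval, and sine and cosine on $[0,2\pi]$. Their format and degree do not depend on the length of the first interval, or on the real coefficients in the defining formulas.

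\subsection{The key proposition}

Let $h\colon\CC\to V$ be a polynomial map and $f=\exp\circ h$. By Theorem \ref{ax}, the Zariski closure of the graph of $f$ is $\CC\times A_f$, where $A_f$ is the smallest coset containing $f(\CC)$. Call $(Y,f)$ \emph{admissible} if $Y\cap(\CC\times A_f)$ is empty or has codimension at least two in $\CC\times A_f$. In that case
\[
Z(Y,f)=\{z\in\CC:(z,f(z))\in Y\}
\]
is closed and discrete. It is empty if $h$ is constant.

\begin{proposition}\label{key}
Fix a family $\mathcal Y$ and an integer $d$. There are a finite set $\Pi$ of quotient maps $\pi\colon A\to A'$ and a function $\mathcal N(H)$ with the following property.

Let $Y$ be a member, let $\deg h\leq d$, and suppose that $(Y,f)$ is admissible. For every $v_0\in V$ and $H\geq2$, the set
\[
\{z\in Z(Y,f):|h(z)-v_0|\leq H\}
\]
is covered by at most $\mathcal N(H)$ sets. Each of them is a single point, or a fibre of $\pi\circ f$ for some $\pi\in\Pi$ with $\dim\pi(A_f)\geq2$.

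One has $\mathcal N(H)=O_\varepsilon(H^\varepsilon)$ for every $\varepsilon>0$. If $A$ is a torus, one can take $\mathcal N(H)=C(\log H)^c$.
\end{proposition}

The main point is the following rigidity statement.

\begin{lemma}\label{path}
Let $(Y,f)$ be admissible. Let $(z(\tau),y(\tau))$, $0\leq\tau\leq1$, be a continuous definable path in $\CC\times V$. Assume that
\begin{enumerate}
\item $(z(\tau),\exp y(\tau))\in Y^\circ$ for all $\tau$;
\item the path $\kappa(\tau)=h(z(\tau))-y(\tau)$ is semialgebraic;
\item $a=\exp y(0)$ belongs to $A_f$.
\end{enumerate}
Then $y$ is constant.
\end{lemma}

\begin{proof}
Suppose not. Let $\tau_0<1$ be maximal such that $y$ is constant on $[0,\tau_0]$. On a short open interval $I$ with left endpoint $\tau_0$, the path is analytic and $y$ is nonconstant.

Let $B\neq0$ be the subgroup attached to $y|_I$ by Theorem \ref{ax}. Let $U$ be the Zariski closure of the arc $(z,\exp y)|_I$. It is irreducible. By continuity,
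\[
(z(\tau_0),a)\in U\subseteq Y\cap\bigl(\CC\times(a+B)\bigr).
\]
Regard $z,y,\kappa$ as germs at a point of $I$. Since $y=h(z)-\kappa$, Theorem \ref{ax} and assumption (2) give
\begin{equation}\label{td}
\td_\CC\CC(\kappa,z,\exp y)\geq\dim B+1,\qquad\td_\CC\CC(\kappa)\leq1.
\end{equation}

First suppose that $z$ is algebraic over $\CC(\kappa)$. Then $\exp y$ has transcendence degree at least $\dim B$ over $\CC(\kappa,z)$, and hence over $\CC(z)$. So $U$ contains $\{z(\tau)\}\times(a+B)$ for $\tau\in I$. By Lemma \ref{cosets}, this contradicts assumption (1).

Now suppose that $z$ is transcendental over $\CC(\kappa)$. Modulo $\Lie B$, the polynomial $h(z)$ equals $\kappa$ plus a constant. Therefore $h$ is constant modulo $\Lie B$. As $a\in A_f$, we get $A_f\subseteq a+B$.

By (\ref{td}), $\dim U\geq\dim B$. Thus $U$ has codimension at most one in the smooth variety $\CC\times(a+B)$. It meets $\CC\times A_f$ at $(z(\tau_0),a)$. Its intersection with $\CC\times A_f$ is then nonempty and of codimension at most one, which contradicts admissibility.
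\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We use induction on $\dim A$. If $A=0$, then $Z(Y,f)$ is empty.

For $B\in\mathcal B$, let $\pi_B\colon A\to A/B$ be the quotient map. The pair $(Y^B,\pi_B\circ f)$ is admissible. Indeed, the map $A_f\to\pi_B(A_f)$ is smooth and surjective, and the preimage of $Y^B$ lies in $Y$. The induction hypothesis therefore covers all $z$ with $(z,f(z))\in Y\setminus Y^\circ$.

It remains to treat $Y^\circ$. We may assume that $h$ is nonconstant. Consider the definable set
\[
X=\{(\kappa,z,y)\in\Lambda_\RR\times\CC\times\mathcal F:\ h(z)=\kappa+y,\ (z,\exp y)\in Y^\circ\}.
\]
Its points with $\kappa\in\Lambda$ correspond bijectively to the remaining points $z$, and for them $f(z)=\exp y$.

The coordinate $\kappa$ differs by a bounded amount from the $\Lambda_\RR$-component of $h(z)$ in $V=\Lambda_\RR\oplus\RR^t$. Subtract a suitable element of $\Lambda$ from both $h$ and $v_0$. Then the points to be counted satisfy $|\kappa|\ll H$. There are finitely many of them. If $A$ is a torus, we intersect $X$ with a bounded box containing them all. This makes $X$ restricted sub-Pfaffian, with format and degree bounded in terms of $\mathcal Y$ and $d$.

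Take a cylindrical cell decomposition of $X$, with the coordinates of $\kappa$ placed first. The number of cells is bounded uniformly in $Y$ and $h$. The fibre of $X$ over a point of $\Lambda$ is definable, and it injects into the countable set $Z(Y,f)$. It is therefore finite. So every cell that contains a point with $\kappa\in\Lambda$ is the graph of a continuous map
\[
\kappa\longmapsto(z(\kappa),y(\kappa))
\]
on a cell $\Theta\subseteq\Lambda_\RR$.

Apply Theorem \ref{blocks} to these cells $\Theta$, in coordinates given by a basis of $\Lambda$. If two lattice points lie in one block, join them by a semialgebraic path in the block and lift it to $X$. Lemma \ref{path} applies to the lift, so the two points have the same $y$. Hence the number of values of $f$ at the points to be counted is at most the number of blocks.

If $\dim A_f\geq2$, the corresponding fibres of $f$ are sets of the permitted kind, with $\pi$ the identity. If $\dim A_f=1$, admissibility says that $Y$ contains no line $\CC\times\{a\}$ with $a\in A_f$. Each value $a$ then accounts for a number of points $z$ bounded in terms of $\mathcal Y$, and we cover them by single points.
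\end{proof}

\section{Estimates for curves of infinite order}\label{trans}

In this section $\dim A\geq2$, the curve $f=\exp\circ h$ is Zariski dense, and $h$ is not polynomial. Put
\[
T=T(r,f),\qquad\eta=(\log T)^{-2},\qquad R=r+\eta.
\]
By Lemma \ref{growth}, $T$ grows faster than every power of $r$. By Borel's growth lemma, $T(r+2\eta,f)\leq eT$ outside a set of finite measure. We consider only large $r$ outside this set.

Call a quantity \emph{negligible} if it is $O_\varepsilon(T^\varepsilon)$ for every $\varepsilon>0$. Thus $r$, $1/\eta$ and $\log T$ are negligible. By Lemma \ref{growth},
\begin{equation}\label{M}
M:=2+\max_{|z|\leq R}|h|\leq T^{1+o(1)},\qquad M_\ab:=2+\max_{|z|\leq R}|h_\ab|\leq T^{1/2+o(1)}.
\end{equation}

\subsection{A zero estimate}

For a fixed $D$, let $\mathcal H_D$ be the finite-dimensional space of functions $P(h(z),\overline{h(z)})$, where $P$ is a polynomial of degree at most $D$.

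\begin{lemma}\label{zeros}
The following statements hold uniformly for nonzero $\Phi\in\mathcal H_D$.
\begin{enumerate}
\item If $\Phi$ is holomorphic, the number of its zeros in $|z|\leq r$, counted with multiplicity, is negligible.
\item Fix $c_0>0$. A set of zeros of $\Phi$ in $|z|\leq r$ whose mutual distances are at least $c_0\eta/M_\ab$ has cardinality at most $M_\ab$ times a negligible quantity.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize $\Phi$ to have norm one in $\mathcal H_D$. Write $\Phi(z)=\widetilde\Phi(z,\bar z)$ with $\widetilde\Phi$ entire. Then $|\widetilde\Phi|\ll M^D$ on the bidisc of radius $R$.

For some $k$, the $k$-jet at the origin is injective on $\mathcal H_D$. Hence there is $z_0$ with $|z_0|\leq\eta/4$ and $|\Phi(z_0)|\gg\eta^k$. For real $\theta$ put
\[
\varphi_\theta(\tau)=\widetilde\Phi(z_0+\tau e^{i\theta},\,\bar z_0+\tau e^{-i\theta}).
\]
This function is $O(M^D)$ on $|\tau|\leq r+3\eta/4$, and $|\varphi_\theta(0)|\gg\eta^k$. By Jensen's formula it has $O((r/\eta)\log T)$ zeros in $|\tau|\leq r+\eta/2$. Taking $\theta=0$ proves (1).

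For (2), divide $\varphi_\theta$ by the Blaschke product of these zeros and apply Harnack's inequality. We obtain a negligible $b$, independent of $\theta$ and $\Phi$, such that
\[
|\varphi_\theta(\tau)|\geq e^{-b}
\]
whenever $|\tau|\leq r+\eta/4$ and $\tau$ is at distance at least $T^{-4}$ from the zeros. Integrating in polar coordinates about $z_0$ shows that $\{|z|\leq r:|\Phi(z)|<e^{-b}\}$ has area at most $T^{-3}$ for large $r$.

The Taylor polynomial $p$ of $\widetilde\Phi$ of total degree $E$ has error $O(M^D(R/\eta)(r/R)^E)$ on the bidisc of radius $r$. Choose a negligible $E$ making this error at most $e^{-b}/3$. Then
\[
\Omega=\{|z|\leq r:\ |p(z,\bar z)|\leq e^{-b}/3\}
\]
contains the zeros of $\Phi$ in $|z|\leq r$ and has area at most $T^{-3}$. Its boundary lies on a real algebraic curve of degree at most $2E+2$.

Take a square grid in general position, with side $\sigma=c_0\eta/(2M_\ab)$. For large $r$ no square lies inside $\Omega$, by (\ref{M}). The curve has $O(E^2)$ components and meets each grid line in $O(E)$ points. So $\Omega$ meets $O(Er/\sigma+E^2)$ squares. Each square contains at most one of the given zeros.
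\end{proof}

\subsection{The preimages of a point}

\begin{proposition}\label{point}
For $a\in A$, the number of distinct $z$ with $|z|\leq r$ and $f(z)=a$ is at most $T^{1/2+o(1)}$.
\end{proposition}

\begin{proof}
Translate so that $a=0$. We must count
\[
Z=\{|z|\leq r:h(z)\in\Lambda\}.
\]
By Lemma \ref{zeros}(1), a nonconstant linear function of $h$ takes any given value a negligible number of times in $|z|\leq r$, uniformly in the value.

Let $\mathcal C$ be the Zariski closure of $h(\CC)$ in $V$. If $\mathcal C$ is a curve, the result follows from this observation, Lemma \ref{lattice} and (\ref{M}). Assume from now on that $\dim\mathcal C\geq2$.

Fix a large $D$. We choose linearly independent $\Phi_1,\dots,\Phi_n\in\mathcal H_D$ with integer values on $Z$, and an integer $m$, as follows.
\begin{itemize}
\item If $A$ is a torus, use monomials in the holomorphic coordinates of $h/(2\pi i)$. We can take $n\gg D^2$. Put $m=1$.
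\item Otherwise, extend a basis of $\Lambda$ to a real basis of $V$, and use monomials in the resulting real coordinates of $h$. The map $(h,\bar h)$ has Zariski closure $\mathcal C\times\overline{\mathcal C}$, so we can take $n\gg D^4$. Put $m=2$.
\end{itemize}
In both cases the $\Phi_i$ are restrictions of entire functions of $m$ variables, which are $O(M^D)$ on the polydisc of radius $R$. Also $D/n^{1/m}\ll1/D$.

Let $0<\delta<1/2$. Suppose that $z_1,\dots,z_n\in Z$ lie in a disc of radius $\delta\eta$ whose centre lies in $|z|\leq r$. Expand the $\Phi_i$ about the centre. Any $n$ distinct monomials in $m$ variables have total degree $\gg n^{1+1/m}$. Cauchy's estimates therefore give
\[
|\det(\Phi_i(z_j))|\leq C_D\,M^{Dn}\,\delta^{c\,n^{1+1/m}},
\]
with $c>0$ absolute. The right side is less than one for $\delta=c_DM^{-c'/D}$, where $c'$ is independent of $D$. The determinant is an integer, so it vanishes.

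Consequently the points of $Z$ in each such disc are zeros of a single nontrivial linear combination of the $\Phi_i$. The number of discs needed to cover $|z|\leq r$ is at most $M^{2c'/D}$ times a negligible quantity.

If $A$ is a torus, Lemma \ref{zeros}(1) gives $\#Z\leq T^{2c'/D+o(1)}$.

Otherwise $h_\ab$ is nonconstant. At the cost of a negligible factor, keep one point of $Z$ for each value of $h_\ab$. These values lie in the period lattice of $A_\ab$, and $|h_\ab'|\ll M_\ab/\eta$ on $|z|\leq r$. So the remaining points have mutual distances $\gg\eta/M_\ab$. Lemma \ref{zeros}(2) gives $\#Z\leq T^{1/2+2c'/D+o(1)}$.

Since $D$ is arbitrary, the proposition follows.
\end{proof}

\section{The inequalities}\label{final}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{shapiro}]
Take $A=\Gm^s$ and $h(z)=(\lambda_1z,\dots,\lambda_sz)$. Let
\[
Y=\Bigl\{(z,x):\ \sum_jP_j(z)x_j=\sum_jQ_j(z)x_j=0\Bigr\}.
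\]
These sets belong to one family, which depends only on $s$.

The coordinate ring of $\CC\times A_f$ is the subring $\CC[z,e^{\pm\lambda_1z},\dots,e^{\pm\lambda_sz}]$ of $\mathcal E$. It is a Laurent polynomial ring over $\CC[z]$, hence a unique factorization domain. Its nonunits remain nonunits in $\mathcal E$, whose units are the functions $ce^{\lambda z}$ with $c\neq0$. Thus $F$ and $G$ are coprime in this subring, and $(Y,f)$ is admissible.

Apply Proposition \ref{key} with $d=1$ and $H\asymp2+Lr$, taking for $v_0$ the value of $h$ at the centre of the disc. It remains to check that $\pi\circ f$ is injective when $\dim\pi(A_f)\geq2$.

Write $\pi(f(z))=(e^{\mu_1z},\dots,e^{\mu_kz})$. If this map has a period $\omega\neq0$, then all $\mu_j$ lie in $(2\pi i/\omega)\ZZ$. Its image then lies in a subtorus of dimension at most one. So every set in the cover has at most one point.
\end{proof}

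\begin{proof}[Proof of Theorem \ref{gcd}]
(1) Here $h$ is polynomial and $A_f=A$. By Lemma \ref{growth}, applied with $r'=2r$, and by the polynomial growth of $h$,
\[
\max_{|z|\leq r}|h|\ll T(r,f),\qquad\max_{|z|\leq r}|h_\ab|\ll T(r,f)^{1/2}.
\]
Proposition \ref{key} covers the points of $Z(Y,f)$ in $|z|\leq r$ by $O(T(r,f)^\varepsilon)$ sets. Each is a point or a fibre of $\pi\circ f$, where $\pi\colon A\to A'$ lies in a fixed finite set and $\dim A'\geq2$.

Such a fibre maps, at most $(\deg h)$-to-one, to lattice points on a translate of the algebraic curve $d\pi(h(\CC))$. By Lemma \ref{lattice}, it has $O(T(r,f)^{1/2+\varepsilon})$ points in $|z|\leq r$.

Next we bound the multiplicities. Consider the algebraic vector field
\[
\partial=\partial/\partial z+h'(z)
\]
on $\CC\times A$. The graph of $f$ is one of its trajectories. Let $\mathcal I_k$ be the ideal sheaf generated by the local equations of $Y$ and their first $k$ derivatives under $\partial$. By Noetherianity, this chain stabilizes at some $k_0$. If $\ord_zf^*Y>k_0$, then all derivatives of the equations vanish at $(z,f(z))$, and the graph lies in $Y$. This is impossible, so all multiplicities are at most $k_0$.

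Integrating in the radius gives
\[
N(r,f,Y)\ll T(r,f)^{1/2+2\varepsilon}\log r.
\]
Since $T(r,f)\gg r$ and $\varepsilon$ is arbitrary, this proves (1).

(2) If $h$ is polynomial, apply (1). Otherwise Proposition \ref{point} bounds the number of distinct intersections.

For the multiplicities, choose a nonconstant linear function $u$ of $h$. At each point of $Y$, the ideal of $Y$ contains a fixed power of the maximal ideal. Hence $\ord_zf^*Y\ll\ord_z(u-u(z))$, which is negligible by Lemma \ref{zeros}(1). The factor $\log r$ from integration is also negligible.

Optimality is shown in \S\ref{complements}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{abc}]
Let $\sigma$ be a local equation of $D$. The equations $\sigma=\partial\sigma=0$ define a closed subscheme $Y\subseteq\CC\times A$, and
\[
N(r,f,Y)=N(r,f,D)-N^{(1)}(r,f,D).
\]
Suppose that $Y$ contained $\CC\times D_1$ for a component $D_1$ of $D$. Since $D$ is reduced, $\partial$ would be tangent to $\CC\times D_1$. Then $D_1$ would contain a translate of $f(\CC)$, contrary to Zariski density. So $Y$ has codimension at least two, and Theorem \ref{gcd}(1) applies.
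\end{proof}

\subsection{Complements}\label{complements}

\noindent\textbf{Optimality.} In $\Gm^2$ take
\[
f(z)=(e^{2\pi iz},e^{2\pi iz^2}),\qquad Y=\{(1,1)\}.
\]
Then $T(r,f)\asymp r^2$ and $N(r,f,Y)\asymp r$. For the reduced divisor $D=\{(x_1-1)(x_2-1)=0\}$, one also has $N(r,f,D)-N^{(1)}(r,f,D)\asymp r$.

The exponent is attained on every simple abelian variety $A$ of dimension at least two as well. Choose $v\in\Lambda\setminus\{0\}$ and put $f(z)=\exp(zv)$. This curve is Zariski dense, $T(r,f)\asymp r^2$, and $f(\ZZ)=\{0\}$. Take $Y=\{0\}$, and take for $D$ a reduced divisor that is singular at $0$.

\medskip\noindent\textbf{Polynomial exponents.} Let $F$ and $G$ be coprime in the ring generated over $\CC[z]$ by the functions $e^{q(z)}$, where $q$ ranges over the polynomials of degree at most $\rho$. Choose a $\ZZ$-basis, modulo constants, for the exponents that occur in $F$ and $G$. It defines a Zariski dense curve in a torus with $T(r,f)\ll r^\rho$. By Theorem \ref{gcd}(1), $F$ and $G$ have $O(r^{\rho/2+\varepsilon})$ common zeros in $|z|\leq r$. For even $\rho$, the functions $\sin\pi z^{\rho/2}$ and $\sin\pi z^\rho$ show that the exponent is optimal.

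\end{document}
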